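\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introthm}{Theorem}
\newtheorem{introcor}[introthm]{Corollary}
\renewcommand{\theintrothm}{\Alph{introthm}}
\numberwithin{equation}{section}

\newcommand{\T}{\mathcal T}
\newcommand{\MF}{\mathcal{MF}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\cK}{\mathcal K}
\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\Ext}{Ext}

\title{Effective counting in every conjugacy class in Teichm\"uller space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\gamma$ be any non-central mapping class of a closed surface of genus $g\ge2$, and let $h=6g-6$. We prove that the number of conjugates of $\gamma$ that move a given point of Teichm\"uller space a distance at most $R$ is $Ce^{hR/2}+O(e^{(h/2-\kappa)R})$. Here $C$ is given by a Thurston volume and $\kappa>0$ depends only on $g$. For pseudo-Anosov $\gamma$, we also obtain a power saving error term in Honaryar's count of the conjugates whose axis meets a ball.
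\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $S$ be a closed oriented surface of genus $g\ge2$, with Teichm\"uller space $\T_g$ and mapping class group $\Gamma$, and put $h=6g-6$. By \cite{ABEM}, there is a constant $c_g>0$ such that for all $X,Y\in\T_g$,
\[
|\{\phi\in\Gamma: d(X,\phi Y)\le R\}|\sim c_g\,e^{hR}.
\]
We study the corresponding problem for the conjugacy class of an element $\gamma\in\Gamma$, whose centralizer we denote by $\Gamma_\gamma$.

We normalize the Thurston measure $\nu$ on $\MF$ so that $\{\zeta:\Ext(\zeta,X)\le1\}$ has measure $1$. This normalization does not depend on $X$ \cite[Theorem 5.10]{Dum}. If $H<\Gamma$ acts properly on a full measure subset of $B\subset\MF$, we set $\nu(H\backslash B)=\int_B\chi\,d\nu$, where $\chi\ge0$ is any function with $\sum_{z\in H}\chi(z\zeta)=1$ almost everywhere on $B$.

Suppose first that $\gamma$ is pseudo-Anosov with axis $\cL_\gamma$, and let
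\[
B_{\Ext}(\cL_\gamma)=\{\zeta\in\MF:\inf_{P\in\cL_\gamma}\Ext(\zeta,P)\le1\}.
\]
Honaryar \cite{Hon1} found asymptotics, without an error term, for the number of orbit points within distance $R$ of the closed geodesic in $\langle\gamma\rangle\backslash\T_g$. Our first result makes this effective.

\begin{introthm}\label{A}
There is $\kappa=\kappa(g)>0$ such that for every pseudo-Anosov $\gamma$, every subgroup $\langle\gamma\rangle\le H\le\Gamma_\gamma$ and every $X\in\T_g$,
\[
|\{H\phi: d(\phi X,\cL_\gamma)\le R\}|
=c_g\,\nu\big(H\backslash B_{\Ext}(\cL_\gamma)\big)\,e^{hR}+O\big(e^{(h-\kappa)R}\big).
\]
\end{introthm}

For $H=\langle\gamma\rangle$, the left side is Honaryar's count multiplied by the order of the stabilizer of $X$. For $H=\Gamma_\gamma$, it is the number of conjugates of $\gamma$ whose axis meets $B(X,R)$.

Our main result counts conjugates by their displacement, which makes sense whether or not $\gamma$ has an axis. Define
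\[
B_\gamma=\{\zeta\in\MF:\ \zeta\text{ and }\gamma\zeta\text{ fill }S,\ \ i(\zeta,\gamma\zeta)\le1\},
\]
\[
\Xi(X,Y)=\nu\{\zeta\in\MF:\Ext(\zeta,X)\Ext(\zeta,Y)\le1\}.
\]
Note that $\Xi(X,X)=1$.

\begin{introthm}\label{B}
There is $\kappa=\kappa(g)>0$ such that the following holds for every non-central $\gamma\in\Gamma$. The volume $\nu(\Gamma_\gamma\backslash B_\gamma)$ is positive and finite, and for all $X,Y\in\T_g$,
\begin{multline*}
|\{\gamma'\text{ conjugate to }\gamma: d(X,\gamma'Y)\le R\}|\\
=c_g\,\Xi(X,Y)\,\nu(\Gamma_\gamma\backslash B_\gamma)\,e^{hR/2}+O\big(e^{(h/2-\kappa)R}\big).
\end{multline*}
\end{introthm}

A central element is its own conjugacy class, so the hypothesis cannot be weakened. Since $\Gamma$ has finitely many conjugacy classes of elements of finite order, we obtain:

\begin{introcor}\label{C}
There is $c'_g>0$ such that the number of finite order elements $\phi\in\Gamma$ with $d(X,\phi Y)\le R$ is $c'_g\,\Xi(X,Y)\,e^{hR/2}+O(e^{(h/2-\kappa)R})$.
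\end{introcor}

\subsection{Remarks and related work}
In negative curvature, the analogue of Theorem \ref{B} goes back to Huber; see \cite{PP,Hon2,BP} for more recent results. In Teichm\"uller space, the earlier results on displacement that we know of are coarse. Han showed that the count is comparable to $e^{hR/2}$ for a suitable power of a pseudo-Anosov \cite{Han1} and for Dehn twists \cite{Han2}. Dowdall and Masur \cite{DM} showed that the finite order elements grow coarsely at the rate $e^{hR/2}$. Theorem \ref{B} and Corollary \ref{C} replace these estimates by asymptotics with a power saving, and they cover every Nielsen--Thurston type.

Even for pseudo-Anosov $\gamma$, Theorem \ref{B} is not a consequence of Theorem \ref{A}. Suppose that a curve $\alpha$ is disjoint from $\gamma\alpha$. For $P=T_\alpha^kX$, both $d(P,\gamma P)$ and $d(P,\cL_\gamma)$ equal $\log k+O(1)$, so displacement is far from twice the distance to the axis. Most of our work goes into showing that such points are rare.

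The dynamical input is due to Arana-Herrera \cite{AH1,AH2}, and our treatment of the main term follows his tracking method \cite{AH3}; compare also \cite{Hon2}. In Section \ref{rare}, two ideas come from \cite{DM}: splitting a geodesic at branch points, and charging each piece according to the dimension of the Teichm\"uller space in which it moves. We do not use the complexity length of \cite{DM} or any of its results. The weight $G$ and the proof of Lemma \ref{volume} are adapted from Eskin and Mirzakhani \cite{EM}.

We do not compute $\kappa$, and we do not give an error term for the volume asymptotics of \cite{Hon1}.

\subsection{Outline of the proof}
Conjugates $\phi^{-1}\gamma\phi$ correspond to cosets $\Gamma_\gamma\phi$. If $Z=\phi X$ lies at distance $r$ from $X$ in the direction $\zeta$, then typically
\[
d(Z,\gamma Z)=2r+\log i(\zeta,\gamma\zeta)+o(1).
\]
We prove a quantitative version in Section \ref{compare}. Together with equidistribution of the directions, it accounts for the cosets having a representative with $r\le R/2+s$, where $s$ is a small multiple of $R$.

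The other cosets are bounded in Section \ref{rare}. We reach $Z$ from a coarse fixed point of $\gamma$ in boundedly many stages, and show that the geodesic $[Z,\gamma Z]$ contains two parallel copies of each stage. At any time, the pieces traversed by this geodesic lie in disjoint subsurfaces, whose Teichm\"uller spaces have total dimension at most $h$. As each stage is paid for twice, there are at most about $e^{hR/2}$ choices for $Z$. Time spent in proper subsurfaces gives an exponential saving, and so does the depth of the coarse fixed point in the thin part. One of the two is at least a definite multiple of $s$. The theorems are deduced in Section \ref{proofs}.

\subsection*{Notation}
We write $a\prec b$ for $a=O(b)$, and $a\asymp b$ if $a\prec b\prec a$. For points, $P\approx Q$ means that their distance is $O(1)$. Implied constants may depend on $g,\gamma,X,Y$ and on auxiliary parameters such as $\epsilon$ and $M$, but never on $R$, $s$, $t$ or the points being counted. The constants $C_g$ and $\kappa>0$ depend only on $g$ and may change from line to line. We assume $R\ge2$.

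\section{Background on Teichm\"uller space}

\subsection*{Extremal length}
Put $\ell_P(\zeta)=\Ext(\zeta,P)^{1/2}$. By \cite{GM,Ker},
\begin{equation}\label{dual}
\ell_P(\zeta)=\max_{\alpha\ne0}\frac{i(\zeta,\alpha)}{\ell_P(\alpha)},
\qquad
e^{d(P,Q)}=\max_{\alpha\neq0}\frac{\ell_Q(\alpha)}{\ell_P(\alpha)}.
\end{equation}
Fix $X$ and let $\Sigma=\{\ell_X=1\}\subset\MF$, with the probability measure $\sigma(E)=\nu((0,1]\cdot E)$. By our normalization of $\nu$, for every $P$,
\begin{equation}\label{shadow}
\sigma\{\zeta\in\Sigma:\ell_P(\zeta)\le e^{-t}\}\le e^{-ht}.
\end{equation}

For a continuous homogeneous function $u$ on $\MF$, let $\|u\|=\max_\Sigma|u|$ and $(\phi u)(\alpha)=u(\phi^{-1}\alpha)$. We identify $\zeta\in\MF$ with the function $i(\zeta,\cdot)$. Then $\|\zeta\|=\ell_X(\zeta)$ and $\|\ell_P\|=e^{d(X,P)}$.

Intersection numbers are Lipschitz in Dehn--Thurston coordinates \cite{LS}. Conversely, these coordinates are piecewise linear functions of the intersection numbers with finitely many curves $\beta_k$ \cite[Expos\'e 6]{FLP}. Hence $\|\zeta-\eta\|$ is comparable to the distance in these coordinates, and
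\begin{equation}\label{finite}
\|\zeta-\eta\|\asymp\max_k|i(\zeta,\beta_k)-i(\eta,\beta_k)|.
\end{equation}

\subsection*{Effective counting and tracking}
Let $r_\phi=d(X,\phi X)$. If $r_\phi>0$, let $\zeta_\phi\in\Sigma$ be the vertical foliation of the initial unit area differential of $[X,\phi X]$. Let $\xi_\phi\in\Sigma$ be the image under $\phi^{-1}$ of the horizontal foliation of the terminal differential. The finitely many $\phi$ with $r_\phi=0$ will be ignored. Fixing Dehn--Thurston coordinates, we can partition $\Sigma\cong\mathcal{PMF}$, for each $0<\lambda<1$, into $O(\lambda^{1-h})$ coordinate cubes of diameter $O(\lambda)$.

\begin{theorem}[Arana-Herrera]\label{AH}
\
\begin{enumerate}
\item[(a)] \textup{(\cite[\S10]{AH1}, \cite[\S3]{AH3})} Uniformly over coordinate cubes $E,E'$,
\[
|\{\phi: r_\phi\le R,\ \zeta_\phi\in E,\ \xi_\phi\in E'\}|=c_g\,\sigma(E)\sigma(E')e^{hR}+O(e^{(h-\kappa)R}).
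\]
\item[(b)] \textup{(\cite[Theorem 1.1]{AH2})} For any two curves $\alpha,\beta$,
\[
i(\alpha,\phi\beta)=e^{r_\phi}\,i(\alpha,\zeta_\phi)\,i(\beta,\xi_\phi)+O(e^{(1-\kappa)r_\phi})
\]
for all $\phi$ outside a set that has $O(e^{(h-\kappa)R})$ elements with $r_\phi\le R$, for every $R$.
\end{enumerate}
\end{theorem}

\subsection*{Subsurface projections}
A \emph{domain} is an isotopy class of connected essential subsurfaces other than pairs of pants; annuli and $S$ itself are allowed. Two distinct domains are \emph{disjoint}, \emph{nested}, or \emph{overlapping}. An annulus around a boundary curve of a non-annular $V$ counts as disjoint from $V$. A multicurve \emph{cuts} $V$ if it cannot be isotoped off $V$.

For non-annular $V$, let $\cC_V$ be the curve graph, $\pi_V(P)$ the projection of a short marking of $P$, and $\T(V)$ the Teichm\"uller space of $V$ with punctures in place of its boundary. For an annulus $V$ with core $\alpha$, let $\cC_V=\T(V)$ be the horoball $\{x+iy:y\ge1\}$ with the metric of curvature $-4$. Here $\pi_V(P)=x_\alpha(P)+iy_\alpha(P)$, where $x_\alpha$ is the twisting and $y_\alpha(P)=\max\{1,1/\Ext(\alpha,P)\}$. Curves crossing $\alpha$ project to height $1$. Mapping classes induce isometries $\cC_V\to\cC_{\phi V}$ that commute with the projections up to bounded error; for annuli these are horizontal translations. We write $d_V$ for the distance between projections.

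The \emph{factors} of a multicurve $A$ are the annuli around its curves and the components of $S\smallsetminus A$ other than pairs of pants. We use the following standard facts, which also hold in each $\T(U)$. The constant $K_0$ depends only on $g$. See \cite{MM1,MM2,Beh,Raf1,Dur,BHS} for (P1)--(P5) and the first part of (P6), and \cite[Theorem 6.1]{Min} for its second part.

\begin{enumerate}
\item[(P1)] The $\cC_V$ are uniformly hyperbolic and the $\pi_V$ are uniformly coarsely Lipschitz.
\item[(P2)] For $K\ge K_0$, the distance $d(P,Q)$ is comparable, up to additive and multiplicative constants depending on $K$, to the sum of those $d_V(P,Q)$ that are at least $K$. In particular, $P\approx Q$ if all $d_V(P,Q)$ are $O(1)$.
\item[(P3)] If $V,W$ overlap, then $\min\{d_V(P,\partial W),d_W(P,\partial V)\}\le K_0$. If $V\subsetneq W$ and $d_V(P,Q)>K_0$, then geodesics from $\pi_W(P)$ to $\pi_W(Q)$ pass within $K_0$ of $\partial V$.
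\item[(P4)] Any three points have a \emph{median} $\mu(P,Q,Q')$, which projects in each $\cC_V$ within $K_0$ of a center of the projected triangle. The map $\mu$ is coarsely $C_g$-Lipschitz.
\item[(P5)] If $d_V(P,Q)\le K$ for all non-annular $V$, then the number of annuli with $d_V(P,Q)\ge K_0$ is bounded in terms of $K$.
\item[(P6)] A multicurve $A$ has bounded length at $P$ if and only if $d_V(P,A)$ is bounded over all $V$ cut by $A$. Only boundedly many $A$ have bounded length at $P$. For such $A$, the point $P$ has coordinates $P_U\in\T(U)$, one for each factor $U$, with $\pi_V(P_U)\approx\pi_V(P)$ for $V\subset U$. All tuples of coordinates occur up to bounded error. If $A$ has bounded length at $P$ and $Q$, then
\[
d(P,Q)=\max_Ud(P_U,Q_U)+O(1).
\]
\end{enumerate}

Let $\cN_U$ be a maximal $1$-separated subset of $\T(U)$, and call its elements \emph{net points}. A ball of bounded radius contains boundedly many of them (see \cite{EM}). Set
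\[
G(P)=\prod_\alpha y_\alpha(P)^{1/2}\ge1 .
\]
At most $h/2$ terms differ from $1$, so $\log G$ is Lipschitz. Define $G$ on $\T(U)$ in the same way, with $G=y^{1/2}$ for an annulus. In the situation of (P6), $G(P)\asymp\prod_UG(P_U)$.

For $0\le\theta\le1$, let $w_\theta(U)=\dim_{\mathbb R}\T(U)$ if $U$ is not an annulus, and $w_\theta(U)=2-\theta$ if it is. For a set $\cU$ of pairwise disjoint domains, let $w_\theta(\cU)$ be the sum over its members. If these are all properly nested in a non-annular domain $U$, then they are among the factors of a non-empty multicurve in $U$. Hence
\begin{equation}\label{budget}
w_\theta(\cU)\le w_\theta(U)-\theta .
\end{equation}

Finally, divide a family $\cV$ of domains into classes by the equivalence relation generated by being non-disjoint. Each class fills a domain, and a domain is disjoint from the latter exactly when it is disjoint from all members of the class. The filled domains are pairwise disjoint, and they form the \emph{support} of $\cV$. Applying \eqref{budget} with $\theta=1$ shows that the support of an increasing family changes at most $h$ times.

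\section{Conjugates with no short conjugator are negligible}\label{rare}

This section proves the following estimate, which is all that we use from it apart from Lemma \ref{volume}(b).

\begin{proposition}\label{key}
There is $\delta=\delta(g)>0$ such that the following holds for all $\gamma\in\Gamma$, $\epsilon>0$ and $s\ge0$. The number of cosets $\Gamma_\gamma\phi$ with $d(\phi X,\gamma\phi X)\le R$ is $O(e^{(h/2+\epsilon)R})$. Among them, the number with $d(\phi X,\Gamma_\gamma X)\ge R/2+s$ is $O(e^{(h/2+\epsilon)R-\delta s})$.
\end{proposition}

\subsection{Weighted volume of balls}

\begin{lemma}\label{volume}
\
\begin{enumerate}
\item[(a)] Let $0\le\theta\le1$ and $\epsilon>0$. For every domain $U$, every $P\in\T(U)$ and every $t\ge0$,
\[
\sum_{Q\in\cN_U\cap B(P,t)}\big(G(Q)/G(P)\big)^\theta\prec e^{(w_\theta(U)+\epsilon)t}.
\]
\item[(b)] There is a compact subset $\cK$ of moduli space with the following property. The endpoints of the geodesics of length $2T$ from $X$ whose second half has no point over $\cK$ are covered by $O(e^{(2h-1/2)T})$ unit balls.
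\end{enumerate}
\end{lemma}

\begin{proof}
For an annulus, $B(P,t)$ has $O(e^{t-u})$ net points with $e^u\le G(Q)/G(P)\le e^{u+1}$, and none unless $|u|\le t+1$. Summing over integers $u$ gives (a).

For non-annular $U$ we induct on $D=\dim\T(U)$. Given $T_0\ge1$, choose a compact subset $\cK$ of the moduli space of $U$ such that, for $P$ not over $\cK$, some curve has length at most $1$ throughout $B(P,T_0+2)$. This curve has at most three factors. By (P6) and induction, such $P$ satisfy
\begin{equation}\label{thin}
\sum_{Q\in\cN_U\cap B(P,T_0+2)}\big(G(Q)/G(P)\big)^\theta\le Ce^{(D-\theta+3\epsilon)T_0},
\end{equation}
with $C$ independent of $T_0$. Fix $T_0$ so that $C\le e^{\epsilon T_0}$.

Now let $P$ be arbitrary and $Q\in B(P,t)$. Mark $[P,Q]$ at the multiples of $T_0$ and move each mark to a nearest net point. Let $P'$ and $P''$ be the first and last marks over $\cK$, if there are any. All other steps outside $[P',P'']$ are governed by \eqref{thin}, except for at most two, which cost a constant factor.

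If $P'$ and $P''$ are time $t'$ apart, there are $O(e^{Dt'})$ choices for $P''$ given $P'$. Indeed, $P''$ is close to an orbit point of $P'$, and the corresponding translate of a fixed filling system of curves has length $O(e^{t'})$ on $P'$. There are $O(e^{Dt'})$ such translates by \cite{ES}. Moreover $G\asymp1$ at $P'$ and $P''$. Multiplying these bounds and summing over the $O(1+t^2)$ positions of $P'$ and $P''$ proves (a), with $5\epsilon$ in place of $\epsilon$.

For (b), take $U=S$, $\theta=1$ and $\epsilon=1/10$, and enlarge $\cK$ to its $1$-neighborhood. Apply (a) to the first half of the geodesic and \eqref{thin} to the steps of the second half, and use $G\ge1$.
\end{proof}

Let $\cU$ be a set of pairwise disjoint domains, possibly empty. We call $(P,Q)$ a \emph{$\tau$-move along $\cU$} if the multicurve $\bigcup_{U\in\cU}\partial U$ has length $O(1)$ at $P$ and $Q$, if $d(P_U,Q_U)\le\tau$ for $U\in\cU$, and if $P_U\approx Q_U$ for the other factors $U$. By (P6), such a move has length at most $\tau+O(1)$, and length $O(1)$ if $\cU$ is empty. By (P6) and Lemma \ref{volume}(a), for given $P$ and $w$,
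\begin{equation}\label{move}
\sum_Q\big(G(Q)/G(P)\big)^\theta\prec e^{(w+\epsilon)\tau},
\end{equation}
where $Q$ runs over the net points reached from $P$, up to bounded error, by a $\tau$-move along some $\cU$ with $w_\theta(\cU)\le w$.

\subsection{Cutting a geodesic into moves}
In the next two lemmas, a geodesic $[P,Q]$ in $\cC_V$ means one joining the projections.

\begin{lemma}\label{cross}
There is $K_1=K_1(g)$ with the following property. Suppose that $[A,B]$ and $[C,D]$ are at least $K_1$ apart in $\cC_V$, and that $[A,C]$ and $[B,D]$ are at least $K_1$ apart in $\cC_W$. Then $V$ and $W$ are disjoint.
\end{lemma}

\begin{proof}
Thinness of quadrilaterals excludes $V=W$. Suppose that $V$ and $W$ overlap. In $\cC_V$, the boundary $\partial W$ is far from both points of one of the pairs $\{A,B\}$, $\{C,D\}$. In $\cC_W$, the boundary $\partial V$ is far from both points of one of $\{A,C\}$, $\{B,D\}$. These two pairs share a point, which contradicts (P3). If $V\subsetneq W$, then one of $[A,C]$, $[B,D]$ stays far from $\partial V$ in $\cC_W$. Since $d_V(A,C)$ and $d_V(B,D)$ are both large, this also contradicts (P3). The case $W\subsetneq V$ is symmetric.
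\end{proof}

\begin{lemma}\label{parallel}
For every $E$ there is $K'$ such that the following holds. Let $U$ be filled by domains $V$ with $d_V(P,Q)\ge K'$, and suppose that $d_W(P,Q)\le K''$ for all $W$ cut by $\partial U$. Suppose also that each $W$ not disjoint from $U$ satisfies one of
\[
\textup{(i)}\ \ d_W(P,P'),\,d_W(Q,Q')\le E,
\qquad
\textup{(ii)}\ \ d_W(P,Q),\,d_W(P',Q')\le E.
\]
Then $\partial U$ has bounded length at $P,Q,P',Q'$, and $P_U\approx P'_U$, $Q_U\approx Q'_U$. The bounds depend only on $g$, $E$ and $K''$.
\end{lemma}

\begin{proof}
Take $K'$ much larger than $E+K_0$. Each filling domain $V$ then satisfies (i), so $d_V(P',Q')$ is large too. By (P3) we have:

$(*)$ If $W$ overlaps or properly contains a filling domain $V$, and $d_W(P,Q)$ and $d_W(P',Q')$ are bounded, then all four points project close to $\partial V$ in $\cC_W$.

A domain $W$ cut by $\partial U$ fails to be disjoint from some $V$ and is not nested in it. So $(*)$ applies, and $\pi_W(\partial V)\approx\pi_W(\partial U)$. By (P6), $\partial U$ has bounded length at all four points.

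Now let $W\subset U$ satisfy (ii), and choose $V$ not disjoint from $W$. Either $(*)$ applies or $W\subsetneq V$. In the latter case one of $P,Q$, say $P$, is far from $\partial W$ in $\cC_V$. As $d_V(P,P')\le E$, (P3) gives $d_W(P,P')\le K_0$, and then (ii) bounds $d_W(Q,Q')$. Thus $d_W(P,P')$ and $d_W(Q,Q')$ are bounded for all $W\subset U$, and (P2) in $\T(U)$ finishes the proof.
\end{proof}

A tuple of points is \emph{aligned} if in every $\cC_V$ its projections lie within $O(1)$ of points occurring in the same order on a geodesic. Teichm\"uller geodesics need not be aligned in the horoballs, but the failure is only logarithmic.

\begin{lemma}\label{monotone}
Let $d(P,Q)\le R$ and $M\ge1$. There is an aligned tuple $P=F_0,F_1,\dots,F_M=Q$ with $d(F_{a-1},F_a)\le R/M+O(\log R)$.
\end{lemma}

\begin{proof}
Let $P_t$ be the geodesic from $P$ to $Q$. For non-annular $V$, the path $\pi_V(P_t)$ is a uniform unparametrized quasi-geodesic \cite[Theorem B]{Raf2}. So it moves monotonically along a geodesic up to an error $O(1)$. We claim that the same holds for an annulus, with error $O(\log R)$.

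Let $\alpha$ be the core. In the flat metric at time $t$, let $m_t$ be the modulus of the flat cylinder of $\alpha$, let $e_t$ be the sum of the moduli of its two expanding annuli, and let $x_t$ be the flat twisting. By \cite[\S3]{Raf2} and \cite[Theorem 4.3]{Raf1},
\[
y_\alpha(P_t)\asymp1+m_t+e_t,\qquad |x_\alpha(P_t)-x_t|\prec y_\alpha(P_t).
\]
The flow deforms the cylinder linearly. So $x_t+im_t$ is within bounded Euclidean distance of a point $z_t$ that travels along a hyperbolic geodesic, or is a real constant if there is no cylinder.

The modulus of an expanding annulus, when large, is comparable to the logarithm of its width divided by the flat length of $\alpha$. Both quantities change by a factor of at most $e^R$, so $e_t\prec e_{t'}+R$ for all $t,t'$. Hence $\pi_\alpha(P_t)$ is within $O(\log R)$ of $z_t+iE$, where $E=e_0+R$. If the geodesic carrying $z_t$ reaches height $E$, then $z_t+iE$ is within $O(1)$ of the point nearest to $z_t$ on the part of that geodesic above height $E$. Otherwise $z_t+iE$ stays in a set of bounded diameter. This proves the claim.

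Let $F'_0,\dots,F'_M$ be equally spaced on $[P,Q]$. Put $F_0=P$, $F_M=Q$ and $F_a=\mu(F_{a-1},F'_a,Q)$ for $0<a<M$. This tuple is aligned. By the above, $d_V(F_a,F'_a)$ is $O(1)$ for non-annular $V$ and $O(\log R)$ for annuli. Now (P5) and (P2) give $d(F_a,F'_a)=O(\log R)$.
\end{proof}

Call two pairs $(P,P')$ and $(Q,Q')$ \emph{parallel} if, for every $V$, either $d_V(P,P')$ and $d_V(Q,Q')$ are both $O(1)$, or $d_V(P,Q)$ and $d_V(P',Q')$ are both $O(1)$.

\begin{proposition}\label{cut}
Fix $k$ and $M$. Let $(Q_0,\dots,Q_k)$ be aligned, with $d(Q_0,Q_k)\le R$, and let $(P_i,P'_i)$ be parallel to $(Q_{i-1},Q_i)$ for $1\le i\le k$. Let $K$ be a sufficiently large constant. Then there are $\tau=R/M+O(\log R)$ and points $P_{a,i}$, $0\le a\le M$, with
\[
P_{0,i}\approx P_i,\qquad P_{M,i}\approx P'_i,\qquad d(P_{a-1,i},P_{a,i})\le C_g\tau,
\]
such that all but at most $kh$ indices $a\in\{1,\dots,M\}$ are \emph{good} in the following sense.
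\begin{enumerate}
\item[(a)] Each $(P_{a-1,i},P_{a,i})$ is a $\tau$-move along a set $\cU_{a,i}$, whose members are filled by domains $V$ with $d_V(P_i,P'_i)\ge K$.
\item[(b)] For $i\neq i'$, the members of $\cU_{a,i}$ are disjoint from those of $\cU_{a,i'}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Apply Lemma \ref{monotone} to $Q_0,Q_k$ and put $P_{a,i}=\mu(P_i,P'_i,F_a)$. The three displayed properties follow from (P2) and (P4).

In $\cC_V$, parametrize a geodesic from $Q_0$ to $Q_k$ by arc length. Choose parameters $f_0\le\dots\le f_M$ and $q_0\le\dots\le q_k$, with $f_0=q_0$ and $f_M=q_k$, that represent the $F_a$ and the $Q_i$ up to $O(1)$. Let $\lambda_V(a,i)$ be the length of $[f_{a-1},f_a]\cap[q_{i-1},q_i]$. Then $d_V(P_{a-1,i},P_{a,i})=\lambda_V(a,i)+O(1)$. Moreover, if $V$ belongs to
\[
\cV_{a,i}(K)=\{V:\lambda_V(a,i)\ge K\},
\]
then these two points project within $O(1)$ of the ends of that intersection. The errors here do not depend on $K$.

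Suppose that $a<a'$ and $i>i'$, and let $V\in\cV_{a,i}(K)$ and $W\in\cV_{a',i'}(K)$. In $\cC_V$, the geodesic $[Q_0,Q_{i-1}]$ is far from $[F_a,Q_k]$. In $\cC_W$, the geodesic $[Q_0,F_a]$ is far from $[Q_{i-1},Q_k]$. By Lemma \ref{cross}, $V$ and $W$ are disjoint.

Declare $a$ to be good if, for every $i$, the families $\bigcup_{b<a}\cV_{b,i}(K)$ and $\bigcup_{b\le a}\cV_{b,i}(K)$ have the same support. At most $kh$ indices are not good. Let $a$ be good and $i>i'$. Each member of $\cV_{a,i}(K)$ is nested in a domain filled by members of the $\cV_{b,i}(K)$ with $b<a$. By the previous paragraph, it is therefore disjoint from every member of $\cV_{a,i'}(K)$.

Choose a constant $K'$ much larger than $kK$, and let $\cU_{a,i}$ be the support of $\cV_{a,i}(K')$. Then (b) holds. To prove (a), let $U\in\cU_{a,i}$ and let $W$ be a domain not disjoint from $U$. Then $\lambda_W(a,i')<K$ for all $i'\ne i$. So the pairs $(F_{a-1},F_a)$ and $(P_{a-1,i},P_{a,i})$ satisfy alternative (i) of Lemma \ref{parallel} if $\lambda_W(a,i)\ge K$, and alternative (ii) otherwise, with $E=kK+O(1)$. If $\partial U$ cuts $W$, then also $\lambda_W(a,i)<K'$.

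By Lemma \ref{parallel}, $\partial U$ has bounded length at all four points, and the two pairs have the same $U$-coordinates up to $O(1)$. By (P6), the $U$-coordinates of $P_{a-1,i}$ and $P_{a,i}$ are at distance at most $d(F_{a-1},F_a)+O(1)\le\tau$. A domain $W$ nested in any other factor has $\lambda_W(a,i)<K'$, so the remaining coordinates agree up to $O(1)$ by (P2).
\end{proof}

\subsection{Coarse fixed points}
In a tree with base point $o$, the \emph{meet} of finitely many points is the last point common to the geodesics from $o$ to them. Given a base point and boundedly many points of $\T_g$, iterated medians produce a point whose projection to each $\cC_V$ is, up to $O(1)$, the meet in an approximating tree. We call this point their meet as well. It is well defined up to $O(1)$ by (P2).

\begin{lemma}\label{root}
There is $n=n(g)$ such that every $Z\in\T_g$ has a \emph{root}: a point $O$ with $O\approx\gamma O$ such that the meet of $Z,\gamma Z,\dots,\gamma^nZ$ based at $O$ is $\approx O$.
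\end{lemma}

\begin{proof}
Let $A$ be the canonical reduction multicurve of $\gamma$. By \cite{Iva} and the uniform lower bound for translation lengths in \cite{MM1}, we can choose $N=N(g)$ so that $\psi=\gamma^N$ has the following properties. It fixes each curve of $A$ and each component of $S\smallsetminus A$. On each component $W$ it is either the identity, or a pseudo-Anosov whose translation length in $\cC_W$ is large compared with $K_0$ and the hyperbolicity constant. It twists a large number of times about each curve of $A$ that borders no pseudo-Anosov component. Put $n=2N$.

\emph{Normalization.} Choose one pseudo-Anosov component $W$ in each $\gamma$-orbit. Take a vertex $p_0\in\cC_W$ of least displacement under $\psi$. The $\psi$-translates of a geodesic $[p_0,\psi p_0]$ form a local geodesic at a large scale, hence a uniform quasi-geodesic. Let $p$ be a vertex on it nearest to $\pi_W(Z)$.

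Let $\psi_W$ be supported on $W$ and agree with $\psi$ there. The elements $\gamma^j\psi_W\gamma^{-j}$ commute with each other and with $\psi$. So their product over $0\le j<N$ lies in $\Gamma_\gamma$. It acts on $\cC_W$ as a positive power of $\psi$, and it is supported on the orbit of $W$. The statement of the lemma is $\Gamma_\gamma$-invariant, so we may assume that $p$ lies in a fixed finite set, for each chosen $W$.

Let $O$ be the meet of $Z,\dots,\gamma^nZ$ based at $X$. Their meet based at $O$ is then $\approx O$. It remains to bound $d_V(O,\gamma O)$. The domains $V$ fall into three $\gamma$-invariant classes.

\emph{Case 1: $V$ is an annulus around a curve of $A$, or is nested in an identity component.} Then $\psi V=V$, and $\psi$ moves every point of $\cC_V$ by $O(1)$. For an annulus, this is because $\psi$ acts by a horizontal translation that moves $\pi_V(X)$, a point of bounded height, by $O(1)$. So $\{Z,\dots,\gamma^nZ\}$ and $\{\gamma Z,\dots,\gamma^{n+1}Z\}$ have the same projections up to $O(1)$. Since $X\approx\gamma X$, we get $d_V(O,\gamma O)=O(1)$.

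In the other two cases we show that, for some $0\le a<N$, the geodesic $[\gamma^aZ,\gamma^{a+N}Z]$ in $\cC_V$ passes within $O(1)$ of $\pi_V(X)$. This gives $\pi_V(O)\approx\pi_V(X)$. The same holds for $\gamma^{-1}V$, so $\pi_V(\gamma O)\approx\pi_V(X)$ as well.

\emph{Case 2: a curve $\alpha$ of $A$ cuts $V$.} Note that $\pi_V(\alpha)\approx\pi_V(X)$. If $\Ext(\alpha,Z)\le1$, then $\pi_V(Z)\approx\pi_V(\alpha)$ and we are done. Otherwise let $W$ be a pseudo-Anosov component bordered by $\alpha$ or, if there is none, the annulus around $\alpha$. Then $d_W(Z,\psi Z)$ is large, and $V$ overlaps or properly contains $W$. By (P3), the geodesic $[Z,\psi Z]$ in $\cC_V$ passes near $\partial W$, and hence near $\pi_V(X)$.

\emph{Case 3: $V$ is nested in a pseudo-Anosov component.} After translating by $\gamma^{-a}$, we may assume that $V\subset W$ for a chosen $W$. Pick $X_p\in\T_g$, depending only on $p$, at which $p$ is short. Then $X_p\approx X\approx\psi X_p$. In $\cC_W$, the geodesic $[Z,\psi Z]$ passes near $p$, which settles the case $V=W$. Moreover, the geodesics $[X_p,Z]$ and $[\psi X_p,\psi Z]$ are far apart in $\cC_W$. If $V\subsetneq W$, one of them stays far from $\partial V$. By (P3), one of $d_V(X,Z)$ and $d_V(X,\psi Z)$ is $O(1)$.
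\end{proof}

\begin{lemma}\label{models}
There is a countable family of points $O_\omega$ such that every $O$ with $O\approx\gamma O$ has a $\Gamma_\gamma$-translate within $O(1)$ of some $O_\omega$, and:
\begin{enumerate}
\item[(a)] $\sum_\omega G(O_\omega)^{-c}<\infty$ for every $c>0$;
\item[(b)] $d(X,O_\omega)\le\log G(O_\omega)+O(1)$;
\item[(c)] at least a fixed multiple of $G(O_\omega)^{1/h}$ elements $z\in\Gamma_\gamma$ satisfy $zO_\omega\approx O_\omega$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d(O,\gamma O)\le C$. At most $h/2$ curves have extremal length less than $1$. So there is $\epsilon_0\asymp1$, $\epsilon_0<1$, such that no curve has extremal length in $(\epsilon_0,e^{2C}\epsilon_0]$ at $O$. The curves of extremal length at most $\epsilon_0$ then form a $\gamma$-invariant multicurve $A$.

Using (P6), define $O'$ by keeping the non-annular coordinates of $O$ and replacing the coordinate of each $\alpha\in A$ by $\pi_\alpha(X)$. Then $O'$ is uniformly thick and $O'\approx\gamma O'$. So $O'\approx\phi X$, where $\phi^{-1}\gamma\phi$ lies in a fixed finite set. After translating by $\Gamma_\gamma$, we may assume that $O'\approx X$. Then $A$ is one of finitely many multicurves.

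The product of the Dehn twists about a $\gamma$-orbit of curves in $A$ lies in $\Gamma_\gamma$. Using these elements, we arrange that $x_\alpha(O)=x_\alpha(X)+O(1)$ for one $\alpha$ in each orbit. Since $O\approx\gamma O$ and $X\approx\gamma X$, it follows that $\pi_\alpha(O)\approx x_\alpha(X)+iy_\alpha$ for all $\alpha\in A$, where $y_\alpha\ge1$ is a power of $2$ that is constant on orbits.

Let the $O_\omega$ be the points with these annular coordinates and with the non-annular coordinates of $X$. They are indexed by $A$ and the $y_\alpha$, which gives (a). Part (b) follows from (P6). For (c), take an orbit with the largest $y_\alpha$, and use the first $y_\alpha$ powers of the product of the twists about it.
\end{proof}

\subsection{Proof of Proposition \ref{key}}
Fix a large integer $M$ and an index $\omega$. Consider the points $Z=\phi X$ with $d(Z,\gamma Z)\le R$ that have a root $O\approx O_\omega$.

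\emph{Step 1: the stages.} Let $Z[a,b]$ be the meet of $\gamma^aZ,\dots,\gamma^bZ$ based at $O$, for $-n\le a\le b\le n+1$. As $O\approx\gamma O$, translation by $\gamma$ shifts both indices by one, up to $O(1)$. Put
\[
Z_j=Z[0,j],\qquad J_j=\mu(Z_{j+1},\gamma^{-1}Z_{j+1},Z_j).
\]
Thus $Z_0=Z$ and $Z_n\approx O$. We call $(J_j,Z_j)$ the $j$-th \emph{stage}, for $0\le j<n$.

Fix $V$ and work in a tree approximating the projections of $O$ and the $\gamma^aZ$. Write $z[a,b]$ for the meets in this tree. For two points on a common geodesic from the base point, write $x\vee y$ for the farther one. Then $J_j$ projects to $z[-1,j]\vee z[0,j+1]$. So $\pi_V(J_j)$ is close to whichever of $\pi_V(\gamma^{-1}Z_{j+1})$ and $\pi_V(Z_{j+1})$ is farther from $\pi_V(O)$. Consequently,
\begin{equation}\label{join}
J_j\text{ is determined up to $O(1)$ by $Z_{j+1}$ and $\omega$,}\qquad G(J_j)\prec G(Z_{j+1})^2 .
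\end{equation}

\emph{Step 2: every stage occurs twice.} For $0\le j\le n$, put
\[
Q_j=\mu(Z,\gamma Z,Z[-j,0]),\qquad Q'_j=\mu(Z,\gamma Z,Z[1,j+1]).
\]
These project to $z[-j,0]\vee z[0,1]$ and $z[1,j+1]\vee z[0,1]$. Hence $Q_n\approx Q'_n$, and the tuple
\[
Z\approx Q_0,\ Q_1,\ \dots,\ Q_n,\ Q'_{n-1},\ \dots,\ Q'_0\approx\gamma Z
\]
is aligned. We claim that $(Q_j,Q_{j+1})$ is parallel to $\gamma^{-j}(Z_j,J_j)$. The latter pair projects to
\[
\big(z[-j,0],\ z[-j-1,0]\vee z[-j,1]\big).
\]
Now $z[-j,1]$ is the nearer to the base point of $z[-j,0]$ and $z[0,1]$. If it equals $z[-j,0]$, both pairs degenerate to a point. If not, it equals $z[0,1]$ and the two pairs coincide. This proves the claim. By the symmetric computation, $(Q'_{j+1},Q'_j)$ is parallel to $\gamma(J_j,Z_j)$.

Apply Proposition \ref{cut} with $k=2n$. After translating by powers of $\gamma$, we get two paths of $M$ steps from $J_j$ to $Z_j$, for each $j$. Call a good index $a$ \emph{full} if some $\cU_{a,i}$ equals $\{S\}$. In that case all other $\cU_{a,i'}$ are empty. Let $p$ be the number of good indices that are not full.

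We claim that the move along $\{S\}$ at a full index belongs to stage $0$. Let $j\ge1$, and suppose that $d_V(J_j,Z_j)$ and $d_W(J_j,Z_j)$ are both large. In $\cC_V$, the segment from $J_j$ to $Z_j$ separates $[O,\gamma^{j+1}Z]$ from $[Z,\gamma Z]$. In $\cC_{\gamma W}$, its translate separates $[O,Z]$ from $[\gamma^{j+1}Z,\gamma Z]$. By Lemma \ref{cross}, $V$ is disjoint from $\gamma W$. So the domains in which stage $j$ has large projection do not fill $S$, and the claim follows from Proposition \ref{cut}(a).

\emph{Step 3: counting.} Put $\theta_j=2^{j-n}/(4h)$. The \emph{type} of $Z$ consists of the set of good indices and the numbers $w_{\theta_0}(\cU_{a,i})$. There are $O(1)$ types, and the type determines $p$. Fix a type. For each of the two paths of stage $j$, add up $w_{\theta_0}(\cU_{a,i})$ over its good steps, and let $\Lambda_j$ be the smaller sum. By Proposition \ref{cut}(b) and \eqref{budget},
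\[
2\sum_{j<n}\Lambda_j\le hM-\theta_0p .
\]

Let $S_j$ be the sum of $G^{\theta_j}$ over the net points that occur as nearest net points to $Z_j$, for some $Z$ of this type. Follow the cheaper path from $J_j$ to $Z_j$. At good steps use \eqref{move} with $\theta=\theta_j$ and $\epsilon=1/M$, noting that $w_{\theta_j}\le w_{\theta_0}$. At the other steps, of which there are at most $2nh$, use Lemma \ref{volume}(a). Together with \eqref{join} and $\theta_{j+1}=2\theta_j$, this gives
\[
S_j\prec e^{(\Lambda_j+C_g)\tau}S_{j+1}.
\]
Also $S_n\prec G(O_\omega)^{1/(4h)}$. Since $G\ge1$, the number of $\phi$ of the given type is
\begin{equation}\label{typecount}
\prec G(O_\omega)^{1/(4h)}\exp\big(\tfrac12hM\tau-\tfrac12\theta_0p\tau+C_g\tau\big).
\end{equation}

\emph{Step 4: distance to the centralizer.} Adding the lengths of the steps, and using the last claim of Step 2, we get
\[
2d(J_0,Z)\le(M+p+C_g)\tau+O(1),
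\qquad
d(J_j,Z_j)\le(p+C_g)\tau+O(1)\quad(j\ge1).
\]
Since $\mu$ is coarsely Lipschitz and $O\approx\gamma O$, we have $d(O,J_j)\le C_g\,d(O,Z_{j+1})+O(1)$. Descending induction from $Z_n\approx O$ gives $d(O,J_0)\le C_g(p+1)\tau+O(1)$. As $M\tau=R+O(\log R)$, Lemma \ref{models}(b) yields
\[
d(Z,\Gamma_\gamma X)\le R/2+C_g(p+1)\tau+\log G(O_\omega)+O(\log R).
\]
With this value of $C_g$, let $\delta=\min\{\theta_0/(2C_g),1/(4h)\}$. If $d(Z,\Gamma_\gamma X)\ge R/2+s$, then \eqref{typecount} is
\[
\prec G(O_\omega)^{1/(2h)}\,R^{O(1)}\exp\big(\tfrac12hR-\delta s+C_gR/M\big).
\]
Without any assumption on $d(Z,\Gamma_\gamma X)$, the same bound holds with $s=0$.

\emph{Step 5: summation.} If $O$ is a root of $Z$ and $z\in\Gamma_\gamma$, then $zO$ is a root of $zZ$. By Lemmas \ref{root} and \ref{models}(c), every coset that we are counting has, for some $\omega$, at least a fixed multiple of $G(O_\omega)^{1/h}$ representatives with a root $\approx O_\omega$. We divide the bound of Step 4 by this number and sum over $\omega$, using Lemma \ref{models}(a). Taking $M$ large in terms of $\epsilon$ completes the proof. \qed

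\section{Comparing Teichm\"uller distances and intersection numbers}\label{compare}

Call $\phi$ \emph{typical} if it lies outside the exceptional sets of Theorem \ref{AH}(b) for all pairs of curves $\beta_k,\beta_l$ from \eqref{finite}. Only $O(e^{(h-\kappa)R})$ elements with $r_\phi\le R$ are not typical.

\begin{lemma}\label{track}
Let $\phi$ be typical, and write $r,\zeta,\xi$ for $r_\phi,\zeta_\phi,\xi_\phi$. Then:
\begin{enumerate}
\item[(a)] $\|\phi\beta-e^r\,i(\beta,\xi)\,\zeta\|\prec e^{(1-\kappa)r}\|\beta\|$ for all $\beta\in\MF$;
\item[(b)] $\|e^{-r}\ell_{\phi X}-\zeta\|\prec e^{-\kappa r}$;
\item[(c)] $e^{d(\phi X,\gamma\phi Y)}=e^{2r}\big(i(\zeta,\gamma\zeta)\,\ell_Y(\xi)+O(e^{-\kappa r})\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{finite}, (a) holds for $\beta=\beta_k$. So for every $\alpha\in\Sigma$ and every $k$,
\[
i(\phi^{-1}\alpha,\beta_k)=e^r\,i(\alpha,\zeta)\,i(\xi,\beta_k)+O(e^{(1-\kappa)r}).
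\]
Using \eqref{finite} again, $\|\phi^{-1}\alpha-e^ri(\alpha,\zeta)\xi\|\prec e^{(1-\kappa)r}$. Evaluating at $\beta$ proves (a). By \eqref{dual}, $\ell_{\phi X}(\alpha)=\max_{\beta\in\Sigma}i(\alpha,\phi\beta)$, so (a) implies (b).

For (c), apply (a) twice. For $\alpha,\beta\in\Sigma$ this gives
\[
i(\phi\alpha,\gamma\phi\beta)=e^{2r}\big(i(\zeta,\gamma\zeta)\,i(\alpha,\xi)\,i(\beta,\xi)+O(e^{-\kappa r})\big).
\]
Divide by $\ell_Y(\beta)$, take the maximum over $\alpha$ and $\beta$, and use \eqref{dual}.
\end{proof}

\begin{lemma}\label{weighted}
Let $B\ge2$, and let $\chi\colon\Sigma\to[0,1]$ and $F\colon\Sigma\times\Sigma\to[B^{-1},B]$ be $B$-Lipschitz. Then for $\rho\ge0$,
\[
\sum_\phi\chi(\zeta_\phi)\,\one\big[e^{r_\phi}F(\zeta_\phi,\xi_\phi)\le e^\rho\big]
=c_g\,e^{h\rho}\iint\chi F^{-h}\,d\sigma\,d\sigma+O\big(B^{h+2}e^{(h-\kappa)\rho}\big).
\]
\end{lemma}

\begin{proof}
Partition $\Sigma$ into cubes of diameter $O(\lambda)$. On a product of two cubes, $\chi$ varies by $O(B\lambda)$ and $\log F$ by $O(B^2\lambda)$. If $B^2\lambda\le1$, we bound the sum over each product from above and below by Theorem \ref{AH}(a). The total error is
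\[
O\big(B^{h+2}\lambda e^{h\rho}+\lambda^{-2h}B^he^{(h-\kappa)\rho}\big).
\]
If $B^2\lambda>1$, this error bound holds trivially. Take $\lambda=e^{-\kappa\rho/(2h+1)}$.
\end{proof}

The last lemma of this section is a quantitative form of unique ergodicity.

\begin{lemma}\label{ue}
For every $t\ge0$, all $\zeta\in\Sigma$ outside a set of measure $O(e^{-\kappa t})$ have the following property: if $\alpha\in\Sigma$ and $i(\alpha,\zeta)\le e^{-t}$, then $\|\alpha-\zeta\|\prec e^{-\kappa t}$.
\end{lemma}

\begin{proof}
Let $T=t/4$. Consider the ray from $X$ with vertical foliation $\zeta$ and horizontal foliation $\zeta^\perp\in\Sigma$. Along it, $\ell(\zeta)=e^{-T'}$ at time $T'$. By Lemma \ref{volume}(b) and \eqref{shadow}, outside a set of $\zeta$ of measure $O(e^{-T/2})$, the ray lies over $\cK$ at some time $T'\in[T,2T]$. It is then within $O(1)$ of some $\phi X$, with $r_\phi=T'+O(1)$ and $\ell_{\phi X}(\zeta)\prec e^{-r_\phi}$. By \eqref{shadow}, the elements $\phi$ that are not typical account for a set of $\zeta$ of measure $O(e^{-\kappa T})$. So assume that $\phi$ is typical.

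Over a compact set, $\ell$ is comparable to the sum of the intersection numbers with the two foliations of any unit area differential. Thus
\[
\|\phi^{-1}\alpha\|=\ell_{\phi X}(\alpha)\prec e^{T'}i(\alpha,\zeta)+e^{-T'}i(\alpha,\zeta^\perp)\prec e^{-r_\phi}.
\]
By Lemma \ref{track}(a), applied to $\beta=\phi^{-1}\alpha$, the foliation $\alpha$ is within $O(e^{-\kappa T})$ of a multiple of $\zeta_\phi$. Both have norm $1$, so $\|\alpha-\zeta_\phi\|\prec e^{-\kappa T}$. The same applies to $\alpha=\zeta$, and the lemma follows.
\end{proof}

\section{Proofs}\label{proofs}

Let $\mathcal F$ be the cone of functions on $\MF$ that consists of the non-zero foliations and the positive multiples of the $\ell_P$. For both theorems, we replace a sum over cosets by a sum over $\Gamma$, using a Lipschitz partition of unity on $\mathcal F$. The Lipschitz constant of a scale invariant function refers to its restriction to $\{\|u\|=1\}$.

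\subsection{Proof of Theorem \ref{A}}
Passing from $\langle\gamma\rangle$ to $H$ divides both the count and the main term by the finite index $[H:\langle\gamma\rangle]$. So let $H=\langle\gamma\rangle$.

Parametrize the axis by arc length so that $\gamma\cL_\gamma(x)=\cL_\gamma(x+L)$ with $L>0$. Normalize the invariant foliations by $\ell_{\cL_\gamma(x)}(\zeta^\pm)=e^{\mp x}$, so that $\gamma\zeta^\pm=e^{\pm L}\zeta^\pm$. For $u\in\mathcal F$, put
\[
n_x(u)=\max_{\alpha\neq0}\frac{u(\alpha)}{\ell_{\cL_\gamma(x)}(\alpha)},
\qquad
\chi(u)=\max\Big\{0,\ 1-\frac1{2L}\Big|\log\frac{u(\zeta^-)}{u(\zeta^+)}\Big|\Big\},
\]
with $\chi(u)=0$ if $u$ vanishes at $\zeta^+$ or $\zeta^-$. By \eqref{dual}, $n_x(\ell_P)=e^{d(P,\cL_\gamma(x))}$ and $n_x(\zeta)=\ell_{\cL_\gamma(x)}(\zeta)$. Also $\sum_j\chi(\gamma^ju)=1$, unless $u$ is a multiple of $\zeta^+$ or $\zeta^-$.

We claim that $u(\zeta^+)+u(\zeta^-)\asymp\|u\|$ on $\mathcal F$. For foliations this holds because $\zeta^+$ and $\zeta^-$ fill. For $u=\ell_P$, choose $\eta\in\Sigma$ with $\ell_P(\eta)=1/\|u\|$. Then $u(\zeta^\pm)\ge\|u\|\,i(\zeta^\pm,\eta)$, and the claim follows from the first case.

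Therefore $\chi$ is Lipschitz, and $u(\zeta^\pm)\asymp\|u\|$ on its support. There we have $\|u\|e^{|x|}\prec n_x(u)$, because $n_x(u)\ge e^{\pm x}u(\zeta^\pm)$. So for a suitable constant $C$, on the support of $\chi$,
\[
\inf_xn_x(u)=F(u):=\min_{|x|\le C}n_x(u).
\]
The function $F$ is Lipschitz and homogeneous, and $F(u)\asymp\|u\|$. The number to be estimated equals
\[
\sum_{\phi\in\Gamma}\chi(\ell_{\phi X})\,\one\big[F(\ell_{\phi X})\le e^R\big].
\]

Only elements with $r_\phi\le R+O(1)$ contribute. Those that are not typical, or have $r_\phi\le R/2$, fall within the error term. For the others, Lemma \ref{track}(b) gives
\[
\chi(\ell_{\phi X})=\chi(\zeta_\phi)+O(e^{-\kappa R}),
\qquad
F(\ell_{\phi X})=e^{r_\phi}F(\zeta_\phi)\big(1+O(e^{-\kappa R})\big).
\]
By Lemma \ref{weighted} with $\rho=R\pm O(e^{-\kappa R})$, the sum is $c_ge^{hR}\int_\Sigma\chi F^{-h}d\sigma+O(e^{(h-\kappa)R})$. Finally,
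\[
\int_\Sigma\chi F^{-h}\,d\sigma=\int_{\{F\le1\}}\chi\,d\nu=\nu\big(\langle\gamma\rangle\backslash B_{\Ext}(\cL_\gamma)\big).\qquad\qed
\]

\subsection{A partition of unity for the centralizer}
Now let $\gamma$ be any non-central element. For $u\in\mathcal F$, define the Lipschitz function
\[
m(u)=\frac{\min_\Sigma(u+\gamma u)}{\|u\|}.
\]
Thus $m(\zeta)>0$ exactly when $\zeta$ and $\gamma\zeta$ fill. For $\zeta\in\Sigma$, $P\in\T_g$ and $z\in\Gamma_\gamma$ we have
\begin{equation}\label{margin}
m(\zeta)\le i(\zeta,\gamma\zeta),\qquad
m(\ell_P)\le2e^{d(P,\gamma P)-2d(X,P)},\qquad
m(u)\,m(zu)\prec e^{-2r_z}.
\end{equation}
For the first inequality, evaluate at $\zeta$. For the second, evaluate at $\alpha\in\Sigma$ with $\ell_P(\alpha)=e^{-d(X,P)}$. For the third, put $b=u+\gamma u$. Then $zb=zu+\gamma zu$, $\|b\|\asymp\|u\|$ and $\|zb\|\asymp\|zu\|$. The function $\|z^{-1}\alpha\|$ on $\Sigma$ takes the values $e^{r_z}$ and $e^{-r_z}$. So $\min_\Sigma zb\le e^{-r_z}\|b\|$ and $\|zb\|\ge e^{r_z}\min_\Sigma b$, which gives the third inequality. In particular, $\Gamma_\gamma$ acts properly on the open set $\{m>0\}\subset\MF$.

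For $t\ge1$, put
\[
\psi_t(u)=\min\big\{1,\max\{0,e^tm(u)-1\}\big\},
\qquad
\chi_t(u)=\frac{\psi_t(u)}{\max\{1,\sum_{z\in\Gamma_\gamma}\psi_t(zu)\}}.
\]
If $\psi_t(u)\ne0$, then by \eqref{margin} only the $O(e^{ht})$ elements with $r_z\le t+O(1)$ contribute to the sum. The map $u\mapsto zu/\|zu\|$ has Lipschitz constant $O(e^{2r_z})$. Hence $\chi_t$ has Lipschitz constant $O(e^{C_gt})$. Moreover,
\begin{equation}\label{unity}
\sum_{z\in\Gamma_\gamma}\chi_t(zu)=\min\Big\{1,\sum_{z\in\Gamma_\gamma}\psi_t(zu)\Big\}.
\end{equation}
The right side increases with $t$, and it equals $1$ if $m(zu)\ge2e^{-t}$ for some $z$. By unfolding and monotone convergence,
\[
V_t:=\int_{B_\gamma}\chi_t\,d\nu=\int_\Sigma\chi_t(\zeta)\,i(\zeta,\gamma\zeta)^{-h/2}\,d\sigma
\]
increases to $V:=\nu(\Gamma_\gamma\backslash B_\gamma)\in[0,\infty]$ as $t\to\infty$. By \eqref{margin}, $V_t\le e^{ht/2}$.

We check that $V>0$. A non-central element acts non-trivially on $\mathcal{PMF}$, and filling uniquely ergodic foliations are dense. So some such $\zeta$ has $[\gamma\zeta]\ne[\zeta]$, and then $\zeta$ and $\gamma\zeta$ fill. Hence $B_\gamma$ has non-empty interior.

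\subsection{Proof of Theorem \ref{B}}
The count in the theorem is the number $N(R)$ of cosets $\Gamma_\gamma\phi$ with $d(\phi X,\gamma\phi Y)\le R$. Let $\eta=\eta(g)>0$ be small, let $R$ be large, and let $\eta R/2\le t\le\eta R$. Put
\[
N_t(R)=\sum_{\phi\in\Gamma}\chi_t(\ell_{\phi X})\,\one\big[d(\phi X,\gamma\phi Y)\le R\big].
\]
We estimate $N_t(R)$ and $N(R)-N_t(R)$ separately.

\emph{The main term.} By \eqref{margin}, only elements with $r_\phi\le(R+t)/2+O(1)$ contribute to $N_t(R)$. Discard those that are not typical or have $r_\phi\le R/4$. For the others, Lemma \ref{track}(b) lets us replace $\chi_t(\ell_{\phi X})$ by $\chi_t(\zeta_\phi)$, with an error $O(e^{C_gt-\kappa R})$ in each term. On the support of $\chi_t$ in $\Sigma$ we have $i(\zeta,\gamma\zeta)\ge e^{-t}$. So by Lemma \ref{track}(c), the condition $d(\phi X,\gamma\phi Y)\le R$ lies between two conditions of the form
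\[
e^{r_\phi}F(\zeta_\phi,\xi_\phi)\le e^{R/2\pm O(e^{t-\kappa R})},
\qquad
F(\zeta,\xi)^2=\max\{i(\zeta,\gamma\zeta),e^{-t}\}\,\ell_Y(\xi).
\]
Apply Lemma \ref{weighted} with $B\asymp e^{C_gt}$, and note that $\int_\Sigma\ell_Y^{-h/2}d\sigma=\Xi(X,Y)$. We obtain
\begin{equation}\label{main}
N_t(R)=c_g\,\Xi(X,Y)\,V_t\,e^{hR/2}+O\big(e^{C_gt}e^{(h/2-\kappa)R}\big).
\end{equation}

\emph{The remainder.} By \eqref{unity}, $N(R)-N_t(R)$ is non-negative. It is at most the number of cosets counted by $N(R)$ all of whose representatives satisfy $m(\ell_{\phi X})<2e^{-t}$. These cosets have $d(\phi X,\gamma\phi X)\le R+O(1)$.

Let $\kappa_1$ be the exponent in Lemma \ref{ue}, and put $s=\kappa_1t/(4h)$. By Proposition \ref{key}, the cosets with $d(\phi X,\gamma\phi X)\le R-s$ or with $d(\phi X,\Gamma_\gamma X)\ge R/2+s$ number
\begin{equation}\label{rest1}
O\big(e^{(h/2+\epsilon)R-\delta s}\big).
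\end{equation}
Each remaining coset has a representative $\phi$ with
\[
r_\phi\le R/2+s,\qquad d(\phi X,\gamma\phi X)\ge R-s,\qquad m(\ell_{\phi X})<2e^{-t}.
\]
The second inequality forces $r_\phi\ge(R-s)/2-O(1)$. At most $O(e^{(h-\kappa)(R/2+s)})$ of these representatives are not typical. For the typical ones, provided that $\eta$ is small, Lemma \ref{track}(b) and Lemma \ref{track}(c) with $Y=X$ place $\zeta_\phi$ in
\[
E=\{\zeta\in\Sigma:\ m(\zeta)\le3e^{-t},\ \ i(\zeta,\gamma\zeta)\ge e^{-3s}/2\}.
\]

Let $\zeta$ lie in the $e^{-t}$-neighborhood of $E$ in $\Sigma$. Then $e^{-3s}\prec i(\zeta,\gamma\zeta)$, and there is $\alpha\in\Sigma$ with $i(\alpha,\zeta)+i(\alpha,\gamma\zeta)\prec e^{-t}$. Suppose that $\zeta$ is outside the exceptional set of Lemma \ref{ue}, applied with $t-O(1)$. Then $\|\alpha-\zeta\|\prec e^{-\kappa_1t}$, so $i(\zeta,\gamma\zeta)\prec e^{-\kappa_1t}$. This is impossible for large $t$, by the choice of $s$. Hence the neighborhood has measure $O(e^{-\kappa_1t})$.

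Apply Lemma \ref{weighted} with $F=1$, $\chi=\max\{0,1-e^t\operatorname{dist}(\cdot,E)\}$ and $\rho=R/2+s$. The number of remaining cosets is then
\begin{equation}\label{rest2}
\prec e^{h(R/2+s)}\big(e^{-\kappa_1t}+e^{C_gt-\kappa R}\big).
\end{equation}

\emph{Conclusion.} Choose $\eta$ and then $\epsilon$ small, both in terms of $g$ only. Combining \eqref{main}, \eqref{rest1} and \eqref{rest2}, we find $\kappa=\kappa(g)>0$ with
\begin{equation}\label{final}
e^{-hR/2}N(R)=c_g\,\Xi(X,Y)\,V_t+O(e^{-\kappa R})
\qquad\text{whenever }\ \eta R/2\le t\le\eta R.
\end{equation}
For $R=2t/\eta$, this applies to both $t$ and $2t$, and gives $V_{2t}-V_t\prec e^{-2\kappa t/\eta}$. Summing over $t,2t,4t,\dots$ shows that $V$ is finite and that $V-V_t\prec e^{-2\kappa t/\eta}$. Substituting this into \eqref{final} with $t=\eta R/2$ proves Theorem \ref{B}. \qed

\end{document}
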